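\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{pro}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\newcommand{\h}{\mathfrak h}
\newcommand{\q}{\mathfrak q}
\newcommand{\p}{\mathfrak p}
\newcommand{\F}{\mathfrak F}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\wz}{\widetilde Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}

\title{\bf Twisted duality of the CAR-Algebra beyond Fock representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
To each even pure state $\omega$ of the self-dual CAR-Algebra we attach a number
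$\kappa(\omega)$, defined by two-point functions, which vanishes on Fock states.
We prove that if $\kappa(\omega)<\log 2$, then twisted duality
$\M(\q)'=\wz\,\M(\q^\perp)\,\wz^*$ holds in the GNS representation for every closed
$\Gamma$-invariant subspace $\q$. This covers a continuum of irreducible
representations that are not equivalent to any Fock representation. The constant
$\log2$ is optimal. The proof rests on a sharp entropy inequality, obtained from
Schur complements of the covariance.

We also show that twisted duality can fail for a half-line in a translation
invariant pure state. The same construction disproves the zero entropy density
conjecture and the half-chain Haag duality conjecture for quantum spin chains.
\end{abstract}

AMS-class: 46L10, 46L30, 81T05, 82B10

\section{Introduction}

Let $\h$ be a separable infinite-dimensional Hilbert space with an anti-unitary
involution $\Gamma$, and let $\omega$ be an even pure state of
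$\mathrm{CAR}(\h,\Gamma)$. In the GNS representation of $\omega$, each closed
$\Gamma$-invariant subspace $\q$ generates a von Neumann algebra $\M(\q)$. One says
that $\q$ satisfies twisted duality if
\begin{equation}\label{Td}
 \M(\q)'=\wz\,\M(\q^\perp)\,\wz^*,
\end{equation}
where the unitary $\wz$ is built from the parity operator.

For Fock states, (\ref{Td}) holds for every $\q$. This was stated by Araki
\cite{Araki} and proved by Foit \cite{Foit}; see also \cite{Wassermann}.
Baumg\"artel, Jurke and Lled\'o \cite{BJL} gave a complete proof in the self-dual
setting, using modular theory and the Halmos decomposition. All these proofs reduce
the problem to the one-particle space, which is possible because the state is
quasi-free. A C*-algebraic version holds without reference to a state
\cite{Robinson}, but it does not pass to weak closures. To our knowledge, no
irreducible non-Fock representation was known to satisfy (\ref{Td}) for all $\q$.

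A state is a Fock state exactly when its covariance $S$ is a projection, i.e.~when
$\eta(S)=0$, where
\[
 \eta(t):=-t\log t-(1-t)\log(1-t).
\]
We measure the deviation from this situation as follows. Modify the state by an even
unitary involving at most $d$ generators, so as to make the sum of the $2d$ largest
singular numbers of $\eta(S)$ as small as possible. Let $\kappa(\omega)$ be the lower
limit of the result as $d\to\infty$. Our main result (Theorem~\ref{Main}) is
\[
 \kappa(\omega)<\log2\quad\Longrightarrow\quad
 \mbox{(\ref{Td}) holds for every closed $\Gamma$-invariant subspace $\q$.}
\]
Fock states have $\kappa=0$, so this contains the theorem of \cite{Foit,BJL}, which
we do not use. It also applies to explicit states with four-fermion correlations
that lie in no Fock representation (Proposition~\ref{NonFock}). The implication
becomes false at $\kappa(\omega)=\log2$ (Theorem~\ref{Critical}).

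The closest recent work is that of Liu and van Luijk \cite{LvL}. They consider two
commuting factors which are generated by increasing sequences of matrix algebras and
act irreducibly together. They show that duality is equivalent to the asymptotic
vanishing of a conditional mutual information. We use a fermionic version $D$ of
their quantity and prove two further facts about it. First, $D$ is bounded by the
singular numbers of $\eta(S)$, for every even state and independently of the position
of $\q$. Second, a failure of duality forces $D$ to be asymptotically at least
$\log2$.

Translation invariance has been expected to give another extension of the Fock case.
It was conjectured that every translation invariant pure state of a spin chain
satisfies Haag duality for half-chains. Proofs were proposed in \cite{KMSW,Mohari},
but the first contains an error, and the conjecture is listed as open in \cite{LvL}.
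There it is shown to be equivalent to the zero entropy density conjecture
\cite{FHM,FZ}, which says that such states have vanishing mean entropy. We disprove
both conjectures, together with their analogues for the CAR-Algebra
(Theorem~\ref{TI} and Corollary~\ref{Spin}).

The paper has six sections. Section~\ref{CAR} fixes the notation and reduces
(\ref{Td}) to a statement about even operators. The upper bound on $D$ is proved in
Section~\ref{Schur}. Section~\ref{Sub} contains the lower bound, the main theorem
and the non-Fock examples. Section~\ref{Crit} treats the value $\kappa=\log2$, and
Section~\ref{Trans} treats translation invariant states. One auxiliary proof is
placed in an appendix.

\section{Even states of the CAR-Algebra}\label{CAR}

We follow the conventions of \cite{Araki,BJL}. The generators $a(f)$ are antilinear
in $f\in\h$ and satisfy $a(f)^*=a(\Gamma f)$ and
$\{a(f),a(g)^*\}=\langle f,g\rangle\1$. By a \emph{subspace} we mean a closed
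$\Gamma$-invariant subspace $E\subseteq\h$, and $\A(E)$ is the C*-algebra generated
by $\1$ and the $a(f)$, $f\in E$. For a unit vector $e=\Gamma e$, the element
$\gamma(e):=\sqrt2\,a(e)$ is a self-adjoint unitary.

A state $\omega$ is \emph{even} if it is invariant under the automorphism
$\vartheta:a(f)\mapsto-a(f)$. In its GNS representation $(\pi,\cH,\Omega)$, this
automorphism is implemented by a self-adjoint unitary $Z$ with $Z\Omega=\Omega$ and
eigenspaces $\cH_\pm$. We usually omit $\pi$ and put $\M(\q):=\A(\q)''$. The twist
operator $\wz:=(\1+iZ)/(1+i)$ satisfies
\[
 \wz a(f)\wz^*=iZa(f),\qquad \wz^2=Z,\qquad \wz\Omega=\Omega .
\]
The first equation gives the inclusion $\supseteq$ in (\ref{Td}).

\subsection{The covariance and the number $\kappa$}

The covariance $S$ of $\omega$ is defined by
$\omega(a(f)a(g)^*)=\langle f,Sg\rangle$. It satisfies $0\le S\le\1$ and
$S+\Gamma S\Gamma=\1$. Put
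\[
 \mu_j(\omega):=\inf\{\|\eta(S)-T\|\mid \operatorname{rank}T<j\},\qquad
 \Sigma_n(\omega):=\mu_1(\omega)+\dots+\mu_n(\omega).
\]
The numbers $\mu_j\in[0,\log2]$ are nonincreasing, and the spectral subspace on which
$\eta(S)>\mu_j$ has dimension less than $j$.

\begin{defi}
Let $\mathcal U_d$ be the set of even unitaries that lie in $\A(E)$ for some subspace
$E$ with $\dim E\le d$. For an even state $\omega$ put
$\omega_U:=\omega(U^*\cdot U)$ and
\[
 \kappa(\omega):=\liminf_{d\to\infty}\ \inf_{U\in\mathcal U_d}\Sigma_{2d}(\omega_U).
\]
\end{defi}

The covariance of a Fock state is a basis projection, i.e.~a projection $P$ with
$P+\Gamma P\Gamma=\1$. Hence Fock states have $\kappa=0$. Given $P$, we put
$\p:=P\h$ and write $c(f):=a(f)$, $f\in\p$, for the annihilation operators.

\begin{lem}\label{Density}
If $t\le\frac12$ and $\omega(c(f)^*c(f))\le t\|f\|^2$ for all $f\in\p$, then
$\mu_1(\omega)\le\eta(t)$.
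\end{lem}
\begin{proof}
Put $M:=2S-\1$ and $J:=2P-\1$. By assumption $PMP\ge(1-2t)P$, and conjugation by
$\Gamma$ gives $-P^\perp MP^\perp\ge(1-2t)P^\perp$. Adding these inequalities yields
$\frac12(JM+MJ)\ge1-2t$. Therefore $\|Mf\|\ge(1-2t)\|f\|$ for all $f\in\h$, so the
spectrum of $S$ lies in $[0,t]\cup[1-t,1]$.
\end{proof}

\subsection{Tensor products and entropy}\label{JW}

A \emph{block} is a subspace $E$ of finite even dimension. In this case $\A(E)$ is a
full matrix algebra, and it contains an even self-adjoint unitary $\Theta_E$ that
implements $\vartheta$ on $\A(E)$. Let $H(E)$ be the von Neumann entropy of the
restriction of the even state $\omega$ to $\A(E)$. For orthogonal blocks put
$H(F|A):=H(F\oplus A)-H(A)$.

Let $E_1,\dots,E_r$ be mutually orthogonal blocks, and let $\mathcal B_i$ be generated
by the operators $\Theta_{E_1}\cdots\Theta_{E_{i-1}}a(f)$, $f\in E_i$. These matrix
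algebras commute with each other and give the Jordan--Wigner factorization
\begin{equation}\label{Fact}
 \cH=\cH_{E_1}\otimes\dots\otimes\cH_{E_r}\otimes\cH_R .
\end{equation}
For $i\le j$, the assignment $a(f)\mapsto\Theta_{E_1}\cdots\Theta_{E_{i-1}}a(f)$ is an
isomorphism of $\A(E_i\oplus\dots\oplus E_j)$ onto
$\mathcal B_i\vee\dots\vee\mathcal B_j$. It fixes the even elements and maps odd
elements to odd elements. Hence the marginal of $\Omega$ on the \emph{consecutive}
factors $i,\dots,j$ has entropy $H(E_i\oplus\dots\oplus E_j)$.

For tensor factors we use the usual notation $I(X:Y)$ and $I(X:Y|W)$ for the mutual
and the conditional mutual information. We freely use strong subadditivity and
monotonicity of relative entropy \cite{OP}. All density matrices to which we apply
them have finite rank. For instance, the ordering $F,A,A'\ominus A$ shows that
\begin{equation}\label{SSA}
 H(F|A')\le H(F|A)\qquad\mbox{for blocks } A\subseteq A'\perp F .
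\end{equation}

For an infinite sequence of blocks, the same construction identifies products of even
states with ordinary product states. We will use von Neumann's criterion \cite{vN}:
the product states given by unit vectors $\psi_n$ and $\psi_n'$ have equivalent GNS
representations iff $\sum_n(1-|\langle\psi_n,\psi_n'\rangle|)<\infty$.

\subsection{The subspace $\q$ and the entropy defect}

Denote the even parts of $\M(\q^\perp)$ and $\M(\q)'$ by
\[
 \cL:=\M(\q^\perp)\cap\{Z\}'\ \subseteq\ \cN:=\M(\q)'\cap\{Z\}' .
\]

\begin{lem}\label{Reduce}
Let $\omega$ be even and pure.
\begin{itemize}
\item[(i)] Twisted duality holds for $\q$ iff it holds for $\q^\perp$.
\item[(ii)] It holds if $\q$ or $\q^\perp$ has finite dimension.
\item[(iii)] If $\q^\perp\ne\{0\}$, it is equivalent to $\cL=\cN$.
\end{itemize}
\end{lem}
\begin{proof}
(i) Take commutants in (\ref{Td}), and use $\wz^*=\wz Z$ and $Z\M(\q)Z=\M(\q)$.

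(ii) Let $e_1,\dots,e_r$ be an orthonormal basis of $\q$ with $\Gamma e_j=e_j$. For
$I\subseteq\{1,\dots,r\}$ let $\gamma_I$ be the ordered product of the $\gamma(e_j)$,
$j\in I$. Then $x\mapsto2^{-r}\sum_I\gamma_Ix\gamma_I^*$ is a weakly continuous
projection onto $\M(\q)'$. By irreducibility, the operators $\wz\gamma_Iy\wz^*$ with
$y\in\A(\q^\perp)$ span a weakly dense subspace of $B(\cH)$. Such an operator
anticommutes with $\gamma(e_j)$ for $j\in I$, so the projection annihilates it unless
$I=\emptyset$. This proves (\ref{Td}). The other case follows from (i).

(iii) The even parts of the two sides of (\ref{Td}) are $\cN$ and $\cL$. Both sides
are invariant under $\mathrm{Ad}\,Z$ and contain an odd unitary $iZ\gamma(e)$,
$e\in\q^\perp$. Each side is therefore generated by its even part and this unitary.
\end{proof}

\begin{defi}
Let $\omega$ be even, and let $\q$ and $\q^\perp$ be infinite-dimensional. A block is
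\emph{adapted} if it has the form $F=F_1\oplus F_2$ with blocks $F_1\subset\q$ and
$F_2\subset\q^\perp$. Its \emph{entropy defect} is
\[
 D_\omega(F):=\inf_{A,B}\big(H(F|A)+H(F|B)\big),
\]
where $A\subset\q\ominus F_1$ and $B\subset\q^\perp\ominus F_2$ run through all blocks.
\end{defi}

Let $A_k$ and $B_k$ be increasing sequences of blocks whose unions are dense in
$\q\ominus F_1$ and $\q^\perp\ominus F_2$. Then
\begin{equation}\label{Limit}
 D_\omega(F)=\lim_{k\to\infty}\big(H(F|A_k)+H(F|B_k)\big).
\end{equation}
Indeed, the projections of a given $A$ into $A_k$ are eventually blocks and converge
to $A$, and similarly for $B$. So (\ref{Limit}) follows from (\ref{SSA}) and the
continuity of entropy in fixed dimension.

The next result is a fermionic version of one implication in \cite[Theorem~A]{LvL}.
It is needed only in Section~\ref{Trans}.

\begin{pro}\label{Converse}
Let $\omega$ be even and pure, and let $\q$ and $\q^\perp$ be infinite-dimensional.
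If (\ref{Td}) holds, then $D_\omega(F)=0$ for every block $F\subset\q$.
\end{pro}
\begin{proof}
The proof is given in the appendix.
\end{proof}

\section{Schur complements and the entropy defect}\label{Schur}

In this section $\omega$ is any even state, and $\q$, $\q^\perp$ are
infinite-dimensional. We write $X_E$ for the compression of an operator $X$ to $E$.
For a block $E$ put $G(E):=\frac12\tr\eta(S_E)$. We begin with the known extremality
of quasi-free states; see \cite{EW} for bosons and \cite[Appendix~B]{PEW} for
fermions.

\begin{lem}\label{Gauss}
For orthogonal blocks $F$ and $A$ we have $H(F|A)\le G(F\oplus A)-G(A)$.
\end{lem}
\begin{proof}
A block $E$ has an orthonormal basis $f_j,\Gamma f_j$ of eigenvectors of $S_E$, with
eigenvalues $t_j,1-t_j$. The projections $n_j:=a(f_j)a(f_j)^*$ commute, and
$\omega(n_j)=t_j$. The quasi-free state $\omega_S$ with covariance $S$ \cite{Araki}
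has on $\A(E)$ the density matrix $\prod_j\big(t_jn_j+(1-t_j)(\1-n_j)\big)$. The
relative entropy of $\omega$ with respect to $\omega_S$ on $\A(E)$ is therefore
$\sum_j\eta(t_j)-H(E)=G(E)-H(E)$, also when some $t_j\in\{0,1\}$. By monotonicity this
quantity increases with $E$.
\end{proof}

Let $X$ be a bounded positive operator on $\h$ with bounded inverse. Fix a block $F$.
For a subspace $L\perp F$ define the operator $X[L]$ on $F$ by
\begin{equation}\label{Min}
 \langle f,X[L]f\rangle:=\min_{l\in L}\,\langle f+l,X(f+l)\rangle,\qquad f\in F .
\end{equation}
The minimizer depends linearly on $f$, and $X[L]$ is the Schur complement of $X_L$ in
$X_{F\oplus L}$. In particular,
\begin{equation}\label{Det}
 \det X_{F\oplus L}=\det X_L\cdot\det X[L]\qquad\mbox{if }\dim L<\infty .
\end{equation}
If subspaces $L_k$ increase and have dense union in $L$, then (\ref{Min}) shows that
$X[L_k]$ decreases to $X[L]$.

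\begin{lem}\label{Inverse}
If $\h=L\oplus F\oplus L'$, then $(X^{-1})[L']=X[L]^{-1}$.
\end{lem}
\begin{proof}
The inverse of a Schur complement is the corresponding corner of the inverse
operator. Let $W$ be the Schur complement of $X_L$ in $X$, which acts on
$F\oplus L'$. Then $W_F=X[L]$ and $W^{-1}=(X^{-1})_{F\oplus L'}$. The same rule,
applied to $W^{-1}$, shows that the inverse of $(X^{-1})[L']$ is $W_F$.
\end{proof}

\begin{teo}\label{Upper}
For every even state $\omega$ and every adapted block $F$,
\[
 D_\omega(F)\le\Sigma_{\dim F}(\omega).
\]
\end{teo}
\begin{proof}
Put $n:=\dim F$, $L:=\q\ominus F_1$, $L':=\q^\perp\ominus F_2$ and $M:=2S-\1$. For
$z>1$ the operators $X_z:=\1-M/z$ and $Y_z:=\1+M/z$ are positive and invertible.
Comparison of power series gives
\begin{equation}\label{Int}
 \eta\Big(\frac{1+x}2\Big)=\log2-\sum_{k\ge1}\frac{x^{2k}}{2k(2k-1)}
 =\log2+\frac12\int_1^\infty\log\Big(1-\frac{x^2}{z^2}\Big)dz,\qquad|x|\le1 .
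\end{equation}
Since $\Gamma M\Gamma=-M$, we have $\det(X_z)_E=\det(Y_z)_E$ for every block $E$. Thus
\[
 G(E)-\frac{\dim E}2\log2=\frac12\int_1^\infty\log\det(X_z)_E\,dz
 =\frac12\int_1^\infty\log\det(Y_z)_E\,dz ,
\]
and the integrals converge absolutely. Take $A_k$ and $B_k$ as in (\ref{Limit}). We
use the first integral for $A_k$ and $F\oplus A_k$, and the second for $B_k$ and
$F\oplus B_k$. Lemma~\ref{Gauss} and (\ref{Det}) give
\begin{equation}\label{Step}
 D_\omega(F)\le n\log2+\frac12\int_1^\infty
 \log\big(\det X_z[A_k]\,\det Y_z[B_k]\big)\,dz .
\end{equation}
The integrands are integrable and decrease in $k$. By monotone convergence we may
replace $A_k,B_k$ by $L,L'$.

Define $\nu_j\in[0,1]$ by $\eta((1+\nu_j)/2)=\mu_j(\omega)$. Fix $z$ and put
$c_j:=1-\nu_j^2/z^2$. The spectral subspace on which $|M|<\nu_j$ has dimension less
than $j$, and $Y_z=(\1-M^2/z^2)X_z^{-1}$. Consequently
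\[
 Y_z\le c_jX_z^{-1}+K_j,\qquad K_j\ge0,\quad\operatorname{rank}K_j<j .
\]
Let $\iota:F\to F\oplus L'$ map $f$ to the vector $f+l$ that minimizes (\ref{Min})
for $X_z^{-1}$ and $L'$. By Lemma~\ref{Inverse},
\[
 Y_z[L']\le\iota^*Y_z\iota\le c_j\,X_z[L]^{-1}+\iota^*K_j\iota .
\]
By the min-max principle, the $j$-th largest eigenvalue of
$X_z[L]^{1/2}\,Y_z[L']\,X_z[L]^{1/2}$ is at most $c_j$. Hence
\[
 \det X_z[L]\,\det Y_z[L']\le\prod_{j=1}^n\Big(1-\frac{\nu_j^2}{z^2}\Big).
\]
Inserting this in (\ref{Step}) and using (\ref{Int}) again, we obtain
$D_\omega(F)\le\sum_{j\le n}\mu_j(\omega)$.
\end{proof}

\section{Twisted duality. The subcritical case}\label{Sub}

We first show that the entropy defect detects states which are distinguished by $\cN$
but not by $\cL$.

\begin{pro}\label{Lower}
Let $\omega$ be even and pure, and let $\q$ and $\q^\perp$ be infinite-dimensional.
Let $\varphi_1,\dots,\varphi_N$ be normal states of $\cN$ that have mutually
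orthogonal supports and coincide on $\cL$. Then for each $\epsilon>0$ there is a
finite-dimensional subspace $E_0$ such that
\[
 D_\omega(F)\ge\log N-\epsilon\qquad\mbox{for all adapted blocks } F\supseteq E_0 .
\]
\end{pro}
\begin{proof}
A unitary $\gamma(e)$ with $e\in\q$ commutes with $\cN$ and maps $\cH_+$ onto
$\cH_-$. So $\cN$ acts faithfully on $\cH_+$, and each $\varphi_i$ is given by a
density matrix on $\cH_+$.

Every unit vector of $\cH_+$ has the form $e^{iK}\Omega$ with $K=K^*\in\{Z\}'$. By
irreducibility and Kaplansky's theorem, $K$ is a strong limit of a bounded net of even
self-adjoint polynomials in the generators. Hence the vectors $U\Omega$,
$U\in\bigcup_d\mathcal U_d$, are dense in the unit sphere of $\cH_+$. Given
$0<\delta<\frac12$, we can therefore find a finite-dimensional subspace $E_0$, even
unitaries $U_{ik}\in\A(E_0)$ and finite convex combinations
\[
 \varphi_i':=\sum_kp_{ik}\,\langle U_{ik}\Omega,\,\cdot\;U_{ik}\Omega\rangle
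 \qquad\mbox{with}\qquad\big\|\varphi_i'|_{\cN}-\varphi_i\big\|\le\delta .
\]

Let $F\supseteq E_0$ be adapted, and let $A,B$ be as in the definition of
$D_\omega(F)$. Use the factorization (\ref{Fact}) for the ordering $A,F_1,F_2,B$.
Complementary marginals of $\Omega$ have equal entropy, so
\[
 H(F|A)+H(F|B)=I(F:R|B)_\Omega .
\]
The $U_{ik}$ are even, so they act only on $\cH_F=\cH_{F_1}\otimes\cH_{F_2}$.
Introduce an auxiliary system $C$ of dimension $N$. The state
$\rho:=N^{-1}\sum_i|i\rangle\langle i|\otimes\varphi_i'$ is obtained from $\Omega$ by a
channel from $F$ to $CF$. Data processing and the chain rule give
\begin{equation}\label{Chain}
 I(F:R|B)_\Omega\ge I(CF_2:R|B)_\rho\ge I(C:R|F_2B)_\rho
 =I(C:F_2BR)_\rho-I(C:F_2B)_\rho .
\end{equation}

The algebra $\cN$ commutes with $\A(A\oplus F_1)$, so it acts on the factors $F_2BR$.
Measuring the support projections of the $\varphi_i$ determines $i$ with error
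probability at most $\delta$. By Fano's inequality,
\[
 I(C:F_2BR)_\rho\ge\log N-\eta(\delta)-\delta\log N .
\]

Among the operators on $\cH_{F_2}\otimes\cH_B$, the even ones belong to $\cL$ by
Subsection~\ref{JW}, and the odd ones are annihilated by every $\varphi_i'$. So the
marginals of the $\varphi_i'$ on $F_2B$ differ by at most $2\delta$ in trace norm.
The marginal of $\rho$ on $CF_2B$ is therefore within $2\delta$ of a product state
with the same marginal on $C$. By the Alicki--Fannes theorem \cite{AF}, the
conditional entropy of $C$ has a modulus of continuity that depends only on $N$. Thus
$I(C:F_2B)_\rho\to0$ as $\delta\to0$, uniformly in $F,A,B$. For small $\delta$ the
assertion follows from (\ref{Chain}).
\end{proof}

\begin{teo}[Twisted Duality]\label{Main}
Let $\omega$ be an even pure state of $\mathrm{CAR}(\h,\Gamma)$ and let $\q$ be any
closed $\Gamma$-invariant subspace.
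\begin{itemize}
\item[(i)] If $N$ normal states of $\cN$ have mutually orthogonal supports and
coincide on $\cL$, then $\log N\le\kappa(\omega)$.
\item[(ii)] If $\kappa(\omega)<\log2$, then
\[
 \M(\q)'=\wz\,\M(\q^\perp)\,\wz^* .
\]
\end{itemize}
\end{teo}
\begin{proof}
By Lemma~\ref{Reduce} we may assume that $\q$ and $\q^\perp$ are infinite-dimensional.

(i) Fix $\epsilon>0$, take $E_0$ from Proposition~\ref{Lower} and put
$b:=2\dim E_0+2$. Let $U\in\A(E)$ be an even unitary, where $\dim E\le d$. The
projections of $E+E_0$ into $\q$ and $\q^\perp$ are $\Gamma$-invariant. Enlarging each
by at most one dimension gives an adapted block $F\supseteq E+E_0$ with
$\dim F\le2d+b$.

If a block $A$ is orthogonal to $F$, then $U$ belongs to $\A(F\oplus A)$ and commutes
with $\A(A)$. So $H(F|A)$ is the same for $\omega$ and $\omega_U$, and
$D_\omega(F)=D_{\omega_U}(F)$. Theorem~\ref{Upper} and the monotonicity of the $\mu_j$
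give
\[
 \log N-\epsilon\le D_{\omega_U}(F)\le\Sigma_{2d+b}(\omega_U)
 \le\Big(1+\frac b{2d}\Big)\Sigma_{2d}(\omega_U).
\]
Take the infimum over $U\in\mathcal U_d$, then let $d\to\infty$, and finally let
$\epsilon\to0$.

(ii) If (\ref{Td}) fails, then $\cL\ne\cN$. By the Hahn--Banach theorem there is a
nonzero hermitian normal functional $\varphi$ on $\cN$ that vanishes on $\cL$. Let
$\varphi=\varphi_+-\varphi_-$ be its Jordan decomposition. Since $\varphi(\1)=0$, we
may rescale $\varphi$ so that $\varphi_\pm$ are both states. They have orthogonal
supports and coincide on $\cL$. Now (i) gives $\kappa(\omega)\ge\log2$.
\end{proof}

\begin{cor}
If $\omega$ is even and pure and $\kappa(\omega)<\log2$, then
$\bigcap_i\M(\q_i)=\M(\bigcap_i\q_i)$ for every family of subspaces $\q_i$.
\end{cor}
\begin{proof}
By (\ref{Td}), both commutants are generated by the algebras
$\wz\M(\q_i^\perp)\wz^*$.
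\end{proof}

We now give non-Fock examples. Fix a basis projection $P$ and a decomposition
$\p=\bigoplus_{n\ge1}\p_n$ with $\dim\p_n=4$. Let $\Omega_n$ be the vacuum in the Fock
space over $\p_n$, and let $\chi_n$ be a unit vector in $\wedge^4\p_n$. For a
nonincreasing sequence $p=(p_n)$ in $[0,\frac12]$, let $\omega^p$ be the product of the
states given by
\[
 \psi_n:=\sqrt{1-p_n}\;\Omega_n+\sqrt{p_n}\;\chi_n .
\]
This state is even and pure.

\begin{pro}\label{NonFock}
We have $\kappa(\omega^p)\le16\liminf_n n\,\eta(p_n)$. If $\sum_np_n=\infty$, then the
GNS representation of $\omega^p$ is not equivalent to the Fock representation of any
basis projection. In particular, the sequences
\[
 p_n=\frac t{(n+2)\log(n+2)},\qquad0<t\le\frac1{25},
\]
give mutually inequivalent irreducible non-Fock representations in which (\ref{Td})
holds for every $\q$.
\end{pro}
\begin{proof}
Some $U\in\mathcal U_{8n}$ replaces $\psi_1,\dots,\psi_n$ by the vacua. The resulting
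state satisfies the hypothesis of Lemma~\ref{Density} with the constant $p_n$. Hence
$\Sigma_{16n}(\omega^p_U)\le16n\,\eta(p_n)$, which proves the first claim.

Suppose that $\omega^p$ is given by a vector $\xi$ in the Fock representation of a
basis projection $P'$. Since $\omega^p$ is even, $\xi$ has definite parity. So
$\xi\otimes\xi$ represents the product state $\omega^p\times\omega^p$ in the Fock
representation of $P'\oplus P'$. The rotation
\[
 T(f\oplus g):=2^{-1/2}\big((f-g)\oplus(f+g)\big)
\]
commutes with $\Gamma\oplus\Gamma$ and $P'\oplus P'$. Its Bogoljubov automorphism is
therefore unitarily implemented in this representation, and it maps
$\omega^p\times\omega^p$ to an equivalent state.

Both states are product states, because $T$ preserves each $\p_n\oplus\p_n$. Let $T_n$
be the second quantization of $T$ on this space, and mark the second copy by a prime.
Then $T_n$ fixes the vacuum and $\chi_n\wedge\chi_n'$, and its four matrix elements
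between $\chi_n$ and $\chi_n'$ all equal $\frac14$. Therefore
\[
 \langle\psi_n\wedge\psi_n',T_n(\psi_n\wedge\psi_n')\rangle
 =(1-p_n)^2+p_n(1-p_n)+p_n^2=1-p_n(1-p_n).
\]
Von Neumann's criterion now forces $\sum_np_n<\infty$.

For the displayed sequences we have $\sum_np_n=\infty$, $n\,\eta(p_n)\to t$ and
$16t\le0.64<\log2$. For two parameters $t\ne t'$, the $n$-th term in von Neumann's
criterion is asymptotic to $(\sqrt t-\sqrt{t'})^2/(2n\log n)$, which is not summable.
\end{proof}

\begin{rem}
(i) Mixing two copies by a rotation is a known test for Gaussianity; see
e.g.~\cite{LB}. Here it is applied to the equivalence class of a representation.

(ii) We do not claim that $\kappa(\omega)<\log2$ is necessary for duality. The
covariances of $\omega$ and $\omega_U$ differ by an operator of finite rank, so
$\kappa(\omega)<\infty$ forces $\eta(S)$ to be compact. Theorem~\ref{Main} therefore
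does not decide the case of a small constant sequence $p_n>0$.
\end{rem}

\section{Twisted duality. The critical case}\label{Crit}

The constant $\log2$ is the contribution to $\Sigma_n$ of a single eigenvalue
$\frac12$ of $S$. We show that one such eigenvalue can destroy duality. As in the
cluster state example of \cite{AHD}, the failure is detected by two vectors which have
the same marginal but are separated by a symmetry operator.

\begin{teo}\label{Critical}
There are an even pure state $\omega$ with $\kappa(\omega)=\log2$ and a subspace $\q$
for which (\ref{Td}) fails.
\end{teo}
\begin{proof}
Let $m_1<m_2<\dots$ be positive integers, to be chosen below. Write
\[
 \h=\mathbb Ce_0\oplus\h',\qquad\h'=\bigoplus_{n\ge1}(\p_n\oplus\Gamma\p_n),
\]
where $e_0=\Gamma e_0$ is a unit vector and $\p_n$ has an orthonormal basis
$e^n_{i,r}$, $1\le i\le m_n$, $1\le r\le5$. Let $\q$ be the subspace generated by
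$e_0$ and all $e^n_{i,r}$ with $r\le3$. Let $\F_n$ be the Fock space over $\p_n$, with
vacuum $\Omega_n$ and parity $Z_n$. Put
\[
 \xi_n:=\frac1{m_n}\sum_{i,j}e^n_{i,1}\wedge e^n_{i,2}\wedge e^n_{i,3}
        \wedge e^n_{j,4}\wedge e^n_{j,5},\qquad
 \psi_n:=\frac{\Omega_n+\xi_n}{\sqrt2},\qquad\psi:=\bigotimes_n\psi_n .
\]

\emph{The state.} On the infinite tensor product
$\mathcal K:=\bigotimes_n(\F_n,\psi_n)$ consider the irreducible representation of
$\A(\h')$ given by
\[
 \pi_0(a(f)):=Z_1\otimes\dots\otimes Z_{n-1}\otimes a(f)\otimes\1\otimes\cdots,
 \qquad f\in\p_n\oplus\Gamma\p_n .
\]
Since $\langle\psi_n,Z_n\psi_n\rangle=0$, it is not equivalent to
$\pi_0\circ\vartheta$. Using the Pauli matrices, define on
$\cH:=\mathbb C^2\otimes\mathcal K$
\[
 \gamma_0:=\pi(\gamma(e_0)):=\sigma_1\otimes\1,\qquad
 \pi(a(f)):=\sigma_2\otimes\pi_0(a(f))\quad(f\in\h'),\qquad Z:=\sigma_3\otimes\1 .
\]
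The restriction of $\pi$ to $\A(\h')$ is $\pi_0\oplus(\pi_0\circ\vartheta)$, and its
commutant is spanned by $\1$ and $\sigma_2\otimes\1$. The latter operator anticommutes
with $\gamma_0$, so $\pi$ is irreducible. The vector $\Omega:=(1,0)\otimes\psi$ is
fixed by $Z$ and thus defines an even pure state $\omega$.

\emph{Failure of duality.} Let $N_n$ count the particles in the modes $e^n_{i,4}$ and
$e^n_{i,5}$. Since $(-1)^{N_n}\psi_n=\psi_n$, the product $\Theta:=\prod_n(-1)^{N_n}$
converges strongly. The operator $Z\Theta$ is even and belongs to $\M(\q^\perp)'$. Its
expectation is $1$ in $\Omega$ and $-1$ in $\gamma_0\Omega$. If (\ref{Td}) held, then
Lemma~\ref{Reduce} would place $Z\Theta$ in the even part of $\M(\q)$. It thus
suffices to show that $\Omega$ and $\gamma_0\Omega$ give the same expectation to each
even monomial in $\gamma_0$ and the creation and annihilation operators of the modes
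with $r\le3$.

An even monomial that does not contain $\gamma_0$ commutes with $\gamma_0$. The
remaining ones have the form $\gamma_0y$, where $y$ is an odd monomial in the other
generators. For them both expectations are multiples of
$\langle\psi,\pi_0(y)\psi\rangle$. Now $y$ has odd degree in some $\p_n$. The $n$-th
tensor factor of $\pi_0(y)$ then anticommutes with $Z_n$ and commutes with $N_n$. The
vectors $\Omega_n$ and $\xi_n$ have definite parity and different eigenvalues of
$N_n$. So this factor has expectation zero in $\psi_n$, and both expectations vanish.

\emph{The value of $\kappa$.} The subspace
$E_n:=\mathbb Ce_0\oplus\bigoplus_{k\le n}(\p_k\oplus\Gamma\p_k)$ has dimension
$d_n=1+10(m_1+\dots+m_n)$. Since
$\gamma_0\pi(a(f))=i\sigma_3\otimes\pi_0(a(f))$, the even part of $\A(E_n)$ acts on
$\cH_+\cong\mathcal K$ as $B(\F_1\otimes\dots\otimes\F_n)\otimes\1$. Hence some
$U\in\mathcal U_{d_n}$ replaces $\psi_1,\dots,\psi_n$ by the vacua.

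The only particle numbers in $\psi_k$ are $0$ and $5$. So single generators and
products of two annihilation operators have expectation zero in $\psi_k$. Moreover,
the vectors $c(e^k_{i,r})\psi_k$ are orthogonal and have squared norm
$t_k:=1/(2m_k)$. The covariance of $\omega_U$ is therefore diagonal. It equals
$\frac12$ on $e_0$, it is a projection on $E_n\ominus\mathbb Ce_0$, and it equals
$1-t_k$ on $\p_k$ and $t_k$ on $\Gamma\p_k$ for $k>n$. Thus
\[
 \Sigma_{2d_n}(\omega_U)\le\log2+2d_n\,\eta(t_{n+1}).
\]
Choose $m_{n+1}$ so large that the last term is at most $1/n$. Then
$\kappa(\omega)\le\log2$, and Theorem~\ref{Main} gives equality.
\end{proof}

\section{Twisted duality. The translation invariant case}\label{Trans}

Let now $\p=\ell^2(\mathbb Z)$ and $\h=\p\oplus\Gamma\p$. For
$\Lambda\subseteq\mathbb Z$ put
$\h(\Lambda):=\ell^2(\Lambda)\oplus\Gamma\ell^2(\Lambda)$. An element is \emph{local}
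if it lies in $\A(\h(\Lambda))$ for a finite $\Lambda$. For an even translation
invariant state $\omega$ put $H_n:=H(\h([1,n]))$. By (\ref{SSA}) the differences
$H_{n+1}-H_n$ are nonincreasing, so the entropy density is
\begin{equation}\label{Mean}
 s(\omega)=\lim_n(H_{n+1}-H_n)=\inf_nH_n/n .
\end{equation}
It is a concave and weak* upper semicontinuous function of $\omega$.

Fix $0<t\le\frac12$ and $0<s_0<\eta(t)$. Let $\cS$ be the set of even translation
invariant states with $s(\omega)\ge s_0$ and
\begin{equation}\label{Occ}
 \omega(c(f)^*c(f))\le t\|f\|^2,\qquad f\in\p .
\end{equation}
This set is convex, weak* compact and metrizable. It contains the product state in
which each site is occupied with probability $t$, whose entropy density is $\eta(t)$.
Mixing with that state shows that the states with $s(\omega)>s_0$ are dense in $\cS$.

For a local element $x$ define
\[
 v_x(\omega):=\sup\big\{|\varphi(x)-\varphi(\1)\omega(x)|\ \big|\
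 0\le\varphi\le\omega\big\}.
\]
A state is pure iff $v_x(\omega)=0$ for all $x$ in a countable dense set of local
elements. The pairs $(\varphi,\omega)$ with $0\le\varphi\le\omega$ form a weak*
compact set, so each $v_x$ is upper semicontinuous.

Pure states are known to be dense among the translation invariant states of a spin
chain \cite{FNW}, but the approximants used there have zero entropy density. The next
lemma makes $v_x$ small at almost no cost in entropy. Its main step, a coherent
superposition of cyclic permutations, is related to the convex split technique of
\cite{ADJ}.

\begin{lem}\label{Approx}
Let $\omega\in\cS$ with $s(\omega)>s_0$, and let $K\in\mathbb N$. There are states
$\omega_n\in\cS$, defined for large $n$, such that for every local $x$
\[
 \omega_n(x)\to\omega(x)\qquad\mbox{and}\qquad
 \limsup_nv_x(\omega_n)\le\|x\|/\sqrt K .
\]
\end{lem}
\begin{proof}
\emph{One cell.} Fix an integer $m\ge K/t$. A cell is an interval of
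$\ell:=nK+2m$ sites, consisting of $K$ segments of length $n$ followed by $2m$ extra
sites. Its Fock space is $\F'\otimes\F''$, where $\F'$ belongs to the segments and
$\F''$ to the extra sites. Label the latter by $e_i,e_i'$,
$i\in\mathbb Z/m\mathbb Z$. The vectors
\[
 \chi_j:=m^{-1/2}\sum_ie_i\wedge e'_{i+j}\in\F'',\qquad0\le j<K,
\]
are orthonormal, and $\|c(f)\chi_j\|^2=\|f\|^2/m$ for $f$ supported on the extra
sites. Hence every unit vector $\chi$ in their span satisfies
$\|c(f)\chi\|^2\le(K/m)\|f\|^2\le t\|f\|^2$.

Let $\rho$ be the density matrix on $\F'$ of the product of the restrictions of
$\omega$ to the $K$ segments. Let $T$ be the second quantization of the cyclic shift
of these $nK$ sites by $n$. It commutes with $\rho$. Define an isometry
$V:\F'\to\F'\otimes\F''$ and a density matrix $\sigma$ by
\[
 V\xi:=K^{-1/2}\sum_{j=0}^{K-1}T^j\xi\otimes\chi_j,\qquad\sigma:=V\rho V^* .
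\]
The state $\sigma$ is even, its entropy is $KH_n$, and its marginal on $\F'$ is
$\rho$. The particle number in $\F''$ is fixed, so the two-point functions between
segments and extra sites vanish. Thus $\sigma$ satisfies (\ref{Occ}) on the cell.

Let $x$ be supported in one segment. Then
\[
 \bar x:=V^*(x\otimes\1)V=K^{-1}\sum_jT^{-j}xT^j
\]
is an average of $K$ translates of $x$ that lie in different segments. These are
uncorrelated in $\rho$, so $\tr\big(\rho\,|\bar x-\omega(x)|^2\big)\le\|x\|^2/K$. A
functional $0\le\varphi\le\sigma$ has a density $V\rho'V^*$ with $0\le\rho'\le\rho$.
The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{Key}
 |\varphi(x)-\varphi(\1)\omega(x)|=\big|\tr\big(\rho'(\bar x-\omega(x))\big)\big|
 \le\|x\|/\sqrt K .
\end{equation}

\emph{The chain.} There are $\ell$ tilings of $\mathbb Z$ by cells. Let
$\sigma^{(1)},\dots,\sigma^{(\ell)}$ be the corresponding products of copies of
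$\sigma$, and put $\omega_n:=\ell^{-1}\sum_a\sigma^{(a)}$. This state is even and
translation invariant, and it satisfies (\ref{Occ}). An interval of length $N$
contains at least $N/\ell-2$ complete cells of each tiling. Additivity and concavity
of the entropy give
\[
 s(\omega_n)\ge\frac{KH_n}\ell\ge\frac{nK}{nK+2m}\,s(\omega).
\]
So $\omega_n\in\cS$ for large $n$.

Let $x$ be supported in an interval of length $r$. Call a tiling good if this interval
lies in one segment. The proportion of tilings that are not good is at most
$\delta_n:=(Kr+2m)/\ell$, which tends to $0$. For a good tiling we have
$\sigma^{(a)}(x)=\omega(x)$. Hence $|\omega_n(x)-\omega(x)|\le2\delta_n\|x\|$.

For an even local $y$, the averages of the translates of $y$ by multiples of $\ell$
converge strongly to $\sigma^{(a)}(y)\1$ in the GNS representation of $\sigma^{(a)}$.
Indeed, their variance tends to zero and they commute asymptotically with all local
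elements. So any two of the states $\sigma^{(a)}$ are equal or disjoint. The GNS
representation of $\omega_n$ is then the direct sum of those of the distinct
$\sigma^{(a)}$, and its commutant is the direct sum of their commutants. It follows
that every $0\le\varphi\le\omega_n$ can be written as
$\varphi=\ell^{-1}\sum_a\varphi_a$ with $0\le\varphi_a\le\sigma^{(a)}$.

For each good tiling apply (\ref{Key}) to the restriction of $\varphi_a$ to the cell
that contains the support of $x$. For the other tilings use the bound $2\|x\|$.
Together with the estimate on $|\omega_n(x)-\omega(x)|$, this gives
$v_x(\omega_n)\le(K^{-1/2}+4\delta_n)\|x\|$.
\end{proof}

\begin{teo}\label{TI}
The pure states in $\cS$ form a dense $G_\delta$ subset of $\cS$. In the GNS
representation of each of them, (\ref{Td}) fails for the half-line
$\q=\h([1,\infty))$.
\end{teo}
\begin{proof}
For local $x$ and $k\in\mathbb N$, the set $\{\omega\in\cS\mid v_x(\omega)<1/k\}$ is
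open by upper semicontinuity and dense by Lemma~\ref{Approx}. The pure states are the
intersection of countably many of these sets, so the first claim follows from Baire's
theorem.

Take $F=\h([1,r])$, $A_k=\h([r+1,r+k])$ and $B_k=\h([1-k,0])$. By (\ref{Limit}) and
(\ref{Mean}),
\begin{equation}\label{Ds}
 D_\omega(F)=2\lim_k(H_{k+r}-H_k)=2r\,s(\omega)>0 .
\end{equation}
The second claim now follows from Proposition~\ref{Converse}.
\end{proof}

\begin{rem}
For these states, (\ref{Ds}), Theorem~\ref{Upper} and Lemma~\ref{Density} give
\[
 s_0\dim F\le D_\omega(F)\le\Sigma_{\dim F}(\omega)\le\eta(t)\dim F .
\]
Since $s_0<\eta(t)$ is arbitrary, the constant $1$ in Theorem~\ref{Upper} is optimal,
even for pure states of arbitrarily small particle density.
\end{rem}

\begin{cor}\label{Spin}
Let $d\ge2$ and $0<s_0<\log d$. The spin chain $\bigotimes_{\mathbb Z}M_d(\mathbb C)$
has translation invariant pure states with entropy density at least $s_0$. In their
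GNS representations the two half-chain algebras are not each other's commutants.
\end{cor}
\begin{proof}
Let $\cS$ be the set of all translation invariant states with $s\ge s_0$. It contains
the trace, whose entropy density is $\log d$. In the proof of Lemma~\ref{Approx} drop
evenness and (\ref{Occ}), let $T$ permute the $K$ segments cyclically, and let the
$\chi_j$ be any $K$ orthonormal vectors on a fixed number of extra sites. The rest of
that proof and the Baire argument are unchanged. For the last statement we use the
theorem of \cite[Section~2.2]{LvL}: a translation invariant pure state of a spin chain
satisfies half-chain Haag duality iff its entropy density is zero.
\end{proof}

\section*{Appendix}

We prove Proposition~\ref{Converse}. We use Frenkel's formula \cite{Frenkel} for the
relative entropy of two density matrices, in the form given in \cite{HT}:
\begin{equation}\label{Fr}
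 H(\rho\|\sigma)=\int_1^\infty\Big(\frac1t\tr(\rho-t\sigma)_+
 +\frac1{t^2}\tr(\sigma-t\rho)_+\Big)dt .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{Converse}]
Write $\cH=\cH_F\otimes\mathcal K$ with $\M(F)=B(\cH_F)\otimes\1$, and put
$k:=\dim\cH_F$. Let $\rho$ be the vector state of $\Omega$ on $B(\cH)$. Let $\sigma$
be the product of the normalized trace on $\cH_F$ with the marginal of $\rho$ on
$\mathcal K$. Then $\rho\le k^2\sigma$, since $\sigma$ is the average of the $k^2$
conjugates of $\rho$ by the monomials $\gamma_I$ of $\A(F)$. With $A_n,B_n$ as in
(\ref{Limit}), consider the type I factors
\[
 \mathcal R_n:=\M(F)\vee\M(F\oplus A_n)',\qquad
 \mathcal T_n:=\M(F)\vee\wz\M(B_n)\wz^* .
\]

The factorization (\ref{Fact}) for the ordering $F,A_n$ gives
$\mathcal R_n=B(\cH_F\otimes\cH_R)$. The marginals of $\Omega$ on $R$ and $FR$ have
entropies $H(F\oplus A_n)$ and $H(A_n)$. Hence
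\begin{equation}\label{R}
 H\big(\rho|_{\mathcal R_n}\big\|\sigma|_{\mathcal R_n}\big)=\log k+H(F|A_n).
\end{equation}

The unitary $W:=(\1+iZ\Theta_F)/(1+i)$ commutes with $\M(F)$ and satisfies
$W\Theta_Fa(f)W^*=iZa(f)$ for $f\in B_n$. So
$\mathcal T_n=W\M(F\oplus B_n)W^*$. Since $Z\Omega=\Omega$, we have
$W^*\Omega=u\Omega$ with a unitary $u\in\M(F)$. Thus $\rho$ has entropy
$H(F\oplus B_n)$ on $\mathcal T_n$. On $\wz\M(B_n)\wz^*$ it has entropy $H(B_n)$, and
therefore
\begin{equation}\label{T}
 H\big(\rho|_{\mathcal T_n}\big\|\sigma|_{\mathcal T_n}\big)=\log k-H(F|B_n).
\end{equation}

The algebras $\mathcal R_n$ decrease to $\M(F)\vee\M(\q)'$. By (\ref{Td}), the
increasing algebras $\mathcal T_n$ generate the same von Neumann algebra. For any
normal functional, the norms of its restrictions to $\mathcal R_n$ and to
$\mathcal T_n$ both converge to its norm on this algebra. This follows from weak
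compactness of the unit ball in the first case and from Kaplansky's theorem in the
second.

Since $2\tr X_+=\|X\|_1+\tr X$, the integrands in (\ref{Fr}) for $\mathcal R_n$ and
for $\mathcal T_n$ have the same pointwise limit. They are bounded by $2$ for
$t\le k^2$ and by $t^{-2}$ for $t>k^2$. By dominated convergence, the difference of
(\ref{R}) and (\ref{T}) tends to zero. In view of (\ref{Limit}), this says that
$D_\omega(F)=0$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AF} R.~Alicki and M.~Fannes, \emph{Continuity of quantum conditional
information}, J.~Phys.~A \textbf{37} (2004), L55--L57.

\bibitem{ADJ} A.~Anshu, V.~K.~Devabathini and R.~Jain, \emph{Quantum communication
using coherent rejection sampling}, Phys.~Rev.~Lett.~\textbf{119} (2017), 120506.

\bibitem{Araki} H.~Araki, \emph{On quasifree states of CAR and Bogoliubov
automorphisms}, Publ.~RIMS \textbf{6} (1970/71), 385--442.

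\bibitem{BJL} H.~Baumg\"artel, M.~Jurke and F.~Lled\'o, \emph{Twisted duality of the
CAR-Algebra}, J.~Math.~Phys.~\textbf{43} (2002), 4158--4179; arXiv:math-ph/0204029.

\bibitem{EW} J.~Eisert and M.~M.~Wolf, \emph{Gaussian quantum channels},
arXiv:quant-ph/0505151.

\bibitem{FHM} M.~Fannes, B.~Haegeman and M.~Mosonyi, \emph{Entropy growth of
shift-invariant states on a quantum spin chain}, J.~Math.~Phys.~\textbf{44} (2003),
6005--6019.

\bibitem{FNW} M.~Fannes, B.~Nachtergaele and R.~F.~Werner, \emph{Abundance of
translation invariant pure states on quantum spin chains},
Lett.~Math.~Phys.~\textbf{25} (1992), 249--258.

\bibitem{FZ} S.~Farkas and Z.~Zimbor\'as, \emph{On the sharpness of the
zero-entropy-density conjecture}, J.~Math.~Phys.~\textbf{46} (2005), 123301.

\bibitem{Foit} J.~J.~Foit, \emph{Abstract twisted duality for quantum free Fermi
fields}, Publ.~RIMS \textbf{19} (1983), 729--741.

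\bibitem{Frenkel} P.~E.~Frenkel, \emph{Integral formula for quantum relative entropy
implies data processing inequality}, Quantum \textbf{7} (2023), 1102.

\bibitem{HT} C.~Hirche and M.~Tomamichel, \emph{Quantum R\'enyi and $f$-divergences
from integral representations}, Commun.~Math.~Phys.~\textbf{405} (2024), 208.

\bibitem{KMSW} M.~Keyl, T.~Matsui, D.~Schlingemann and R.~F.~Werner, \emph{On Haag
duality for pure states of quantum spin chains}, Rev.~Math.~Phys.~\textbf{20} (2008),
707--724.

\bibitem{LvL} R.~Liu and L.~van Luijk, \emph{An entropic characterization of Haag
duality}, arXiv:2609.13550.

\bibitem{AHD} R.~Liu, L.~van Luijk, P.~Naaijkens, Y.~Ogata, A.~Stottmeister,
D.~Wallick and H.~Wilming, \emph{Approximate Haag duality is almost exact},
arXiv:2612.03617.

\bibitem{LB} X.~Lyu and K.~Bu, \emph{Fermionic Gaussian testing and non-Gaussian
measures via convolution}, arXiv:2409.08180.

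\bibitem{Mohari} A.~Mohari, \emph{Translation invariant pure state on
$\otimes_{\mathbb Z}M_d(\mathbb C)$ and Haag duality}, Complex Anal.~Oper.~Theory
\textbf{8} (2014), 745--789.

\bibitem{vN} J.~von Neumann, \emph{On infinite direct products}, Compositio
Math.~\textbf{6} (1939), 1--77.

\bibitem{OP} M.~Ohya and D.~Petz, \emph{Quantum Entropy and Its Use}, Springer, 1993.

\bibitem{PEW} F.~Pastawski, J.~Eisert and H.~Wilming, \emph{Towards holography via
quantum source-channel codes}, arXiv:1611.07528.

\bibitem{Robinson} P.~L.~Robinson, \emph{`Twisted duality' in the C* Clifford
algebra}, arXiv:1407.3326.

\bibitem{Wassermann} A.~Wassermann, \emph{Operator algebras and conformal field
theory III}, Invent.~Math.~\textbf{133} (1998), 467--538.
\end{thebibliography}

\end{document}
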